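\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\rot}{{\rm rot}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}[section]
\newcommand{\Proof}{\par\medbreak\noindent{\it Proof: }}

\begin{document}

\begin{frontmatter}

\title{1-d Quantum Harmonic Oscillator with Time Quasi-periodic Perturbation of Order Two: Exponential Growth of Sobolev Norms without Resonance}
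\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb the 1-d quantum harmonic oscillator of frequency $E$ by an operator of order two which is quasi-periodic in time, with a fixed Diophantine frequency vector in $\R^2$. When the perturbation is a small quadratic form, Liang, Zhao and Zhou showed that Sobolev norms are bounded for a.e. non-resonant $E$. We prove that typical perturbations of the same order behave differently:
\begin{itemize}
\item For an open and dense set of small perturbations, smooth or analytic, Sobolev norms grow exponentially on a set of $E$ of positive measure on which the rotation vector is Diophantine.
\item For a generic perturbation of any size, such sets accumulate on every KAM parameter.
\end{itemize}
In classical terms, strange non-chaotic attractors occur with positive measure in generic families of arbitrarily weakly forced circle flows.
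\end{abstract}

\end{frontmatter}

\section{Introduction and main results}

We study the Schr\"odinger equation
\begin{equation}\label{eq}
{\rm i}\partial_t u=\frac{E}{2}H_0u+W(\theta+\omega t,x,-{\rm i}\partial_x)u,\qquad x\in\R,
\end{equation}
under the following assumptions:
\begin{itemize}
\item $H_0=-\partial_x^2+x^2$, $E$ is a real parameter, and $\theta\in\T^2$, where $\T=\R/2\pi\Z$;
\item $\omega\in\R^2$ is {\it Diophantine}: for some $\gamma,\tau>0$, $|\la k,\omega\ra|\geq\gamma|k|^{-\tau}$ for all integer vectors $k\neq0$ (we use the same word for vectors of $\R^3$);
\item $W$ is a smooth real symbol, quantized by Weyl's rule. In the polar coordinates $(x,\xi)=(r\sin\varphi,r\cos\varphi)$, for $r\geq1$,
$$W=\frac{r^2}{2}f(\theta,\varphi)+W_1,\qquad |\partial_\theta^\alpha\partial_{x,\xi}^{\alpha'}W_1|\leq C_{\alpha,\alpha'}\,r^{2-2\varsigma-|\alpha'|},$$
for some $\varsigma\in(0,1]$. The lower order term $W_1$ need not be small;
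\item the {\it principal part} $f$ belongs to $X$, which is either $C^\infty(\T^3,\R)$ or the Banach space of real functions with a bounded holomorphic extension to a given strip.
\end{itemize}
Quadratic forms correspond to $f=f_0(\theta)+f_1(\theta)\cos2\varphi+f_2(\theta)\sin2\varphi$. At high energy the classical angle obeys
\begin{equation}\label{circle}
\varphi'=E+f(\theta+\omega t,\varphi).
\end{equation}
Let $\Phi^t_\theta:\R\to\R$ be the flow of (\ref{circle}), and $A_t(\theta):=\max_\varphi(\partial_\varphi\Phi^t_\theta(\varphi))^{-1}\geq1$. The {\it rotation number} and the {\it Lyapunov exponent} are
$$\rho(E):=\lim_{t\to\infty}\frac{\Phi_\theta^t(\varphi)}{t},\qquad \chi(E):=\lim_{t\to\infty}\frac{\ln A_t(\theta)}{t}.$$
The first limit is uniform in $(\theta,\varphi)$, and is continuous and non-decreasing in $E$ \cite{Her83}. The second exists and is constant for a.e. $\theta$ by Kingman's theorem. We call $E$ {\it resonant} if $(\omega,\rho(E))$ is rationally dependent. Our subject is the set
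$$\CN(f):=\{E\in\R:\ (\omega,\rho(E))\ \hbox{is Diophantine and}\ \chi(E)>0\},$$
which contains no resonant parameter.

\subsection{Growth of Sobolev norms without resonance}

Let $\CH^s$ be the domain of $H_0^{s/2}$, with norm $\|u\|_s=\|H_0^{s/2}u\|_{L^2}$.

\begin{Theorem}\label{thm_main}
Let $\omega\in\R^2$ be any Diophantine vector and $\CI$ any open interval. There are a neighbourhood $\CV$ of $0$ in $X$ and an open and dense subset $\CG\subset\CV$ such that
$${\rm Leb}\big(\CN(f)\cap\CI\big)>0,\qquad\forall\ f\in\CG.$$
If $W$ has principal part $f$ and $E\in\CN(f)$, then for a.e. $\theta$ and every $s>0$, the solutions to Eq. (\ref{eq}) with initial condition in a dense subset of $\CH^s$ satisfy
$$\lim_{t\to+\infty}\frac1t\ln\|u(t)\|_s=\frac{s}{2}\chi(E)>0 .$$
\end{Theorem}

Let us compare this with what was known. For small analytic quadratic $W$, Bambusi-Gr\'ebert-Maspero-Robert \cite{BGMR18} proved reducibility for most frequencies. Using Eliasson's theorem \cite{Eli92}, Liang-Zhao-Zhou \cite{LZZ21} then described almost every parameter, with $\omega$ fixed: Sobolev norms grow exponentially inside the resonance intervals, polynomially at their ends, and are bounded for a.e. other $E$. In particular $\CN(f)$ is a null set for these $W$. Further growth rates for polynomial perturbations were found in \cite{LLZ22,LZZ24}.

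For perturbations of order less than two, reducibility for most frequencies is proved in \cite{Bam18}, and a Diophantine condition gives the upper bound $t^\epsilon$ \cite{BGMR21}. The growth obtained by Delort \cite{Del14} and Maspero \cite{Mas23} comes from resonant forcing. The picture is similar for transport equations, where the perturbation also has the order of the main operator: they are reducible for most parameters \cite{FGMP19}, and the exponential growth of Rivi\`ere-Rotolo \cite{RR25} and Rotolo \cite{Rot25} takes place at a resonance.

These results suggest that, for a small perturbation and up to a null set of parameters, only resonance produces growth. Theorem \ref{thm_main} shows that this is special to quadratic forms. At order two it fails generically, for every Diophantine $\omega$.

\subsection{Coexistence with stable parameters}

The second half of Theorem \ref{thm_main} is an instance of a general formula.

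\begin{Theorem}\label{thm_rate}
Let $U_\theta(t)$ be the propagator of Eq. (\ref{eq}). For every $E$, a.e. $\theta$ and every $s>0$,
$$\lim_{t\to+\infty}\frac1t\ln\|U_\theta(t)\|_{\CH^s\to\CH^s}=\frac s2\chi(E),$$
and $\frac1t\ln\|U_\theta(t)u\|_s$ has the same limit for a dense set of $u\in\CH^s$.
\end{Theorem}

Call $E$ a {\it KAM parameter} of $f$ if $(\omega,\rho(E))$ is Diophantine and a change of variable $\varphi=\tilde\varphi+h(\theta+\omega t,\tilde\varphi)$, $h\in C^\infty(\T^3)$, turns (\ref{circle}) into $\tilde\varphi'=\rho(E)$. Then $\chi(E)=0$, so no solution grows exponentially. For small $f$, classical KAM theory shows that these parameters fill most of any given bounded interval. The next theorem has no smallness assumption.

\begin{Theorem}\label{thm_dense}
Let $\omega\in\R^2$ be Diophantine. For $f$ in a residual subset of $X$, the set $\CN(f)$ has positive measure in every neighbourhood of every KAM parameter of $f$.
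\end{Theorem}

\begin{Remark}
Two frequencies are needed: with periodic forcing, a non-resonant flow is uniquely ergodic and $\chi=0$. With $d\geq3$ Diophantine frequencies, functions of two of the angles give arbitrarily small $f$ with ${\rm Leb}(\CN(f))>0$, but we do not prove genericity there. We give no useful lower bound for ${\rm Leb}(\CN(f))$.
\end{Remark}

\subsection{Consequence for forced circle flows}

\begin{Corollary}\label{cor}
For $f\in\CG$ and for a set of $E\in\CI$ of positive measure, the flow (\ref{circle}) on $\T^3$ has a Diophantine rotation vector, is not topologically conjugate to a minimal linear flow, and has a strange non-chaotic attractor, i.e., a finite-valued measurable invariant graph which has negative exponent and is not continuous.
\end{Corollary}

For periodic forcing a Diophantine rotation number implies smooth linearizability \cite{Yoc84}. The same holds for small ${\rm sl}(2,\R)$-systems, with smallness independent of $\rho$ \cite{Eli92}. For nonlinear flows, the smallness required in the linearization theorems \cite{Her83,KWYZ18} depends on the Diophantine constant of $\rho$. Corollary \ref{cor} shows that this dependence cannot be removed, even after discarding a null set of parameters.

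Strange non-chaotic attractors were constructed by Herman \cite{Her83} and, by parameter exclusion, by Young \cite{You97}, Bjerkl\"ov \cite{Bje05} and J\"ager \cite{Jag09,Jag13}. Rajasekar \cite{Raj26} treats maps with two competing attracting regions. The exclusion arguments start from hyperbolic fibre maps or strong forcing. Small coupling examples, such as Bourgain's \cite{Bou02}, choose the frequency after the coupling. Here $\omega$ is fixed first, and the hyperbolicity has to be produced by the dynamics.

It comes from two successive passages through saddle-nodes. Just outside a resonance interval, the return map of (\ref{circle}) is a map of $\T^2$ preserving a linear foliation (see \cite{HL22} for such maps). It is the sum of a very long translation and of a nonlinear term which converges, as in parabolic implosion \cite{NPT83,Dou94}. When the translation is close to a lattice vector, this map is slow-fast and has canard orbits, as do the flows in \cite{GI01}. A Mather invariant \cite{Yoc95} makes its attracting and repelling curves tangent. The resulting system has a very large number of attracting curves. We show that they merge into one for suitable parameters, using a model related to double rotations \cite{BK95,SIA05}. We conclude by an induction in the manner of \cite{You97,Jag13}.

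\smallskip

Section \ref{sec_quantum} proves Theorem \ref{thm_rate}. Section \ref{sec_abstract} contains an abstract theorem on non-uniform hyperbolicity. In Section \ref{sec_return} we construct the return map and state two non-degeneracy conditions. Section \ref{sec_verify} shows that they imply the hypotheses of the abstract theorem, and Section \ref{sec_proof} that they are generic. A KAM lemma is proved in the appendix.

\section{Classical flow and quantum flow: proof of Theorem \ref{thm_rate}}\label{sec_quantum}

The propagator is unitary on $L^2$ and bounded on $\CH^s$, uniformly in $\theta$ and for bounded $t$ \cite{MR17}. We use the Weyl calculus for the symbol classes of \cite{Shu01}, in which $H_0^s$ has principal symbol $r^{2s}$. We may assume $\varsigma\leq s$.

Fix $T>0$. Along the flow of $\frac{r^2}2(E+f)$ we have $r(t)^2=r(0)^2/\partial_\varphi\Phi^t_\theta$. Let $p_t$, $0\leq t\leq T$, be the function $r^{2s}$ transported backwards from time $T$ by this flow, and cut off near the origin. Thus $p_0=r^{2s}(\partial_\varphi\Phi_\theta^T)^{-s}$ for large $r$. The terms of order $2s$ cancel in $\partial_tp_t^W+{\rm i}[\frac E2H_0+W,p_t^W]$, which therefore has order $2s-2\varsigma$. Integrating $\frac d{dt}\la p_t^Wu(t),u(t)\ra$ gives
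\begin{equation}\label{egorov}
\|U_\theta(T)u\|_s^2=\la p_0^Wu,u\ra+O_T\big(\|u\|^2_{s-\varsigma}\big).
\end{equation}
Testing (\ref{egorov}) on coherent states going to infinity along a ray, we get $\|U_\theta(T)\|\geq A_T(\theta)^{s/2}$. This is the lower bound.

G\aa rding's inequality and interpolation give
$$\|U_\theta(T)u\|_s\leq2A_T(\theta)^{s/2}\|u\|_s+C_T\|u\|_0.$$
As the $L^2$ norm is conserved,
$$\|U_\theta(nT)\|\leq(1+nC_T)\prod_{j=0}^{n-1}2A_T(\theta+jT\omega)^{s/2}.$$
Apply Birkhoff's theorem, and let $T\to\infty$ along a sequence for which the translation by $T\omega$ is ergodic. This is the upper bound.

Finally, choose unit vectors $v_n\in\CH^s$ with $\|U_\theta(n)v_n\|_s\geq\frac12\|U_\theta(n)\|$. Given $u_0\in\CH^s$ and $c>0$, put $u=u_0+c\sum n^{-2}\zeta_nv_n$, with $\zeta_n$ independent and uniform in $[0,1]$. Conditioning on all variables but $\zeta_n$, we see that $\|U_\theta(n)u\|_s\leq cn^{-4}\|U_\theta(n)\|$ has probability at most $4n^{-2}$. Almost surely this happens for finitely many $n$, and then $u$ has the stated growth rate.\qed

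\medskip

The rest of the paper is classical. We divide angles and frequencies by $2\pi$, so that $\T=\R/\Z$, and $x$ now denotes a point of $\T$. We write $\|\cdot\|$ for the distance to $\Z$.

\section{Non-uniform hyperbolicity with many attracting curves}\label{sec_abstract}

\subsection{An abstract theorem}

Let $\beta$ satisfy $\|j\beta\|\geq\gamma|j|^{-\tau}$ for $j\neq0$, with $\tau>1$, and put $x_t=x+t\beta$ for $t\in\Z$. Let $m\geq2$ be an integer. Let $F_x:\R\to\R$ be increasing diffeomorphisms commuting with $y\mapsto y+m$, of class $C^1$ in $x\in\T$, in $y$, and in a parameter $\mu$ ranging over an interval $\Sigma$. We write $F_x^t=F_{x_{t-1}}\circ\cdots\circ F_x$, $y_t=F^t_x(y_0)$ and $\rot(\mu)=\lim y_t/t$.

Let $I\subset\T$ be an interval of length $2\lambda$. A {\it visit} is a time $t$ with $x_t\in I$, and a {\it step} is the passage from one visit to the next. We make three hypotheses.
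\begin{itemize}
\item[(H1)] The first derivatives of $F$ and $F^{-1}$ are bounded by $C_0$. There are $C^1$ functions $a_i,r_i$ on $I\times\Sigma$, $i\in\Z$, with first derivatives bounded by $\lambda^{-C_0}$, such that $a_{i+m}=a_i+m$, $r_{i+m}=r_i+m$ and
$$a_i-r_{i-1}\geq\lambda^{C_0}\quad(i\in\Z),\qquad r_i-a_i\geq\lambda^{C_0}\quad(i\notin m\Z),$$
$$r_0-r_{-1}\geq\lambda^{C_0},\qquad a_1-a_0\geq\lambda^{C_0}.$$
\item[(H2)] $S:=a_0-r_0$ is $C^2$, $\partial_x^2S\leq-1$ and $\partial_\mu S\geq1/C_0$. The interval $J(\mu)=\{S\geq0\}$ lies in the middle half of $I$, and its length takes every value in $(0,\lambda^2]$.
\item[(H3)] If $0$ and $t>0$ are consecutive visits, then
\begin{align*}
|F^t_x(y)-a_{i-t}(x_t)|_1&\leq\eps&&\hbox{where }\ r_{i-1}(x)+\eps\leq y\leq r_i(x)-\eps,\\
|(F^t_x)^{-1}(y)-r_{i+t}(x)|_1&\leq\eps&&\hbox{where }\ a_i(x_t)+\eps\leq y\leq a_{i+1}(x_t)-\eps.
\end{align*}
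Here $|\cdot|_1$ bounds a function and its first derivatives in $(x,\mu,y)$.
\end{itemize}

\begin{Theorem}\label{thm_abs}
Assume (H1)--(H3), with $\lambda$ small enough depending on $\gamma,\tau,C_0$, and
\begin{equation}\label{sizes}
\ln(1/\eps)\geq\lambda^{-\frac1{3\tau}},\qquad\tau^{2m}\leq\lambda^{-\frac1{10\tau}}.
\end{equation}
Then, for $\mu$ in a set of positive measure,
\begin{itemize}
\item[(i)] $\displaystyle\limsup_{\mu'\to\mu}\frac{\rot(\mu')-\rot(\mu)}{\mu'-\mu}>0$;
\item[(ii)] for $x$ in a set of positive measure, there is $y$ such that
$$\limsup_{t\to+\infty}\tfrac1t\ln\partial_yF^t_x(y)<0.$$
\end{itemize}
\end{Theorem}

In this section $C$ depends only on $\gamma,\tau,C_0$. We put $B:=\exp(\lambda^{-\frac1{8\tau}})$. Any fixed power of $1/\lambda$ is much smaller than $B$, and any fixed power of $B$ is much smaller than $1/\eps$. Recall that an interval of length $l$ is met by any $Cl^{-\tau}$ consecutive points $x_t$.

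\subsection{Merging of the attracting curves}

Given an interval $J$ of length $\ell$, define $\sigma_x:\Z\to\Z$ by
$$\sigma_x(i)=i\quad\hbox{if }x\in J\hbox{ and }i\in m\Z\ \ \hbox{(a {\it slip})},\qquad\sigma_x(i)=i-1\quad\hbox{otherwise}.$$
This models the index of the curve $a_i$ followed by an orbit. A {\it word} of length $L$ is a composition $\sigma^L_x=\sigma_{x_{L-1}}\circ\cdots\circ\sigma_x$. Words are non-decreasing and commute with $i\mapsto i+m$. The {\it rank} of a word is the number of classes mod $m$ in its image.

Put $D_n(\ell)=\int_\T\sigma_x^n(0)\,dx$, a Lipschitz function of $\ell$. If $\ell\notin\Z+\beta\Z$, moving either endpoint $c$ of $J$ gives $D_n'(\ell)=\sum_{j=0}^{n-1}d_j$, where
\begin{equation}\label{dj}
d_j={\bf 1}_{m\Z}\big(\sigma^j_{c-j\beta}(0)\big)\,\big(\sigma_{c+\beta}^{n-j-1}(0)-\sigma_{c+\beta}^{n-j-1}(-1)\big)\in[0,m].
\end{equation}

\begin{Lemma}\label{lem_sync}
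There are $\ell_*\in[\lambda^C,\lambda^2/2]$ and $L_*\leq B$ such that, whenever $|\ell-\ell_*|\leq2/B$:
\begin{itemize}
\item[(a)] every word of length $L_*$ has rank one;
\item[(b)] if $x$ is within $1/B$ of an endpoint of $J$, then
$$\sigma^{L_*}_{x-L_*\beta}(\Z)=m\Z,\qquad\sigma^{L_*}_{x+\beta}(0)=\sigma^{L_*}_{x+\beta}(-1)+m.$$
\end{itemize}
On this range of $\ell$ we have $\lim_n\sigma^n_x(0)/n=m\ell+{\rm const}$ for a.e. $x$.
\end{Lemma}

\Proof Until it slips, an orbit of $\sigma$ is in $m\Z$ once every $m$ iterates. If $\ell=\lambda^2/2$, the rotation by $m\beta$ reaches $J$ within $\lambda^{-C}$ iterates. Hence $D_n(\lambda^2/2)-D_n(0)\geq\lambda^Cn-1$. Since $0\leq D_n'/n\leq m\leq1/\lambda$, Fatou's lemma shows that $\limsup D_n'/n>0$ on a subset of $(0,\lambda^2/2)$ of measure at least $\lambda^C$. As $\tau>1$, this subset contains a point $\ell_*$ with
\begin{equation}\label{nonres}
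\|\ell_*+j\beta\|\geq\lambda^{C}(1+|j|)^{-\tau},\qquad\forall\ j\in\Z.
\end{equation}

Take $\ell=\ell_*$. By (\ref{nonres}), each word of length $L$ occurs on an interval of $x$ of length at least $\lambda^CL^{-\tau}$. So it is a factor of every word of length $L':=\lceil\lambda^{-C}L^{\tau^2}\rceil$. Let $N(L)\in[1,m]$ be the least rank of a word of length $L$. It is non-increasing in $L$. Iterating $L\mapsto2L'+1$ at most $m$ times from $L=1$, we find $L$ with $N(L)=N(2L'+1)=:N$. Put $L_*=L'$. Then all words of length between $L_*$ and $2L_*+1$ have rank exactly $N$, and by (\ref{sizes})
$$\ln L_*\leq C\tau^{2m}\ln(1/\lambda)\leq\lambda^{-\frac1{9\tau}}.$$

Let $c$ be an endpoint of $J$, ${\sf u}=\sigma^{L_*}_{c-L_*\beta}$ and ${\sf v}=\sigma^{L_*}_{c+\beta}$. Since $D_n'(\ell_*)$ is unbounded, $d_j\neq0$ for some $n$ and some $L_*\leq j<n-L_*$. Hence $0\in{\sf u}(\Z)$ and ${\sf v}(0)\neq{\sf v}(-1)$. Taking $x$ on either side of $c$ gives two words ${\sf v}\circ\sigma_x\circ{\sf u}$, both of rank $N$. So both maps ${\sf v}\circ\sigma_x$ are bijections from the classes of ${\sf u}(\Z)$ to the classes of ${\sf v}(\Z)$. They agree on every class other than that of $0$, and therefore also on this one. Thus ${\sf v}(0)\equiv{\sf v}(-1)$ mod $m$. It follows that ${\sf v}(0)={\sf v}(-1)+m$ and $N=1$.

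This proves (a), and (b) at the endpoints, for $\ell=\ell_*$. By (\ref{nonres}), the points $c-j\beta$ with $c\in\partial J$ and $|j|\leq L_*$ are much more than $1/B$ apart. So (a) and (b) hold on the stated ranges. There $d_j=m$ for $L_*\leq j<n-L_*$, so $D_n'/n\to m$ uniformly. The last assertion follows by Kingman's theorem.\qed

\medskip

We shall use a symmetry. The hypotheses are preserved when time is reversed and $(\beta,y,a_i,r_i)$ is replaced by $(-\beta,-y,-r_{-i},-a_{-i})$. The function $S$ does not change, and a word ${\sf w}$ becomes the word $\tilde{\sf w}$ with the same letters in the opposite order. One checks on a single letter, and hence for all words, that
\begin{equation}\label{dual}
{\sf w}(i)+j\geq0\iff i+\tilde{\sf w}(j)\geq0.
\end{equation}
In particular, for words of rank one,
\begin{equation}\label{dual1}
{\sf w}(i)=p+m\Big\lfloor\frac{i-q}m\Big\rfloor\ \ \forall i\quad\iff\quad\tilde{\sf w}(j)=-q+m\Big\lfloor\frac{j+p}m\Big\rfloor\ \ \forall j.
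\end{equation}
So (a) and (b) also hold for the reversed system.

\subsection{Proof of Theorem \ref{thm_abs}}

Let $\Sigma_0$ be the interval of $\mu$ on which $\big||J(\mu)|-\ell_*\big|\leq1/B$, and write $J(\mu)=[c_0^-,c_0^+]$. By (H2), $\max S\geq|J|^2/8$, so the maximum point of $S$ is at distance at least $\lambda^C$ from $c_0^\pm$. Hence
\begin{equation}\label{slopes}
B^{-1}\leq\mp\partial_xS\leq B,\qquad B^{-1}\leq\partial_\mu S\leq B\qquad\hbox{for }|x-c_0^\pm|\leq1/B,
\end{equation}
and $|\Sigma_0|\geq B^{-3}$. Put
$$\eps_n=\eps^{2^{n-1}},\qquad M_n=5^nB^2,\qquad N_n=\eps_n^{-\frac1{10\tau}}.$$

We construct sets $\Sigma_0\supset\Sigma_1\supset\cdots$, each a finite disjoint union of intervals called {\it pieces}. On the pieces of $\Sigma_n$ we construct $C^1$ functions $c_n^\pm$ with
\begin{equation}\label{cn}
B^{-3}\leq\pm\partial_\mu c_n^\pm\leq B^3,\qquad|c^\pm_{n+1}-c_n^\pm|\leq4B\eps_n^2.
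\end{equation}
Let $I_n^\pm=[c_n^\pm-\eps_n,c_n^\pm+\eps_n]$ and $I_n=I_n^+\cup I_n^-$. These sets decrease with $n$. We write $2I_n$ when the radii are doubled. The words built from $J_n=[c_n^-,c_n^+]$ are called $n$-words. Lemma \ref{lem_sync} applies to them, and $J_n$, $J_{n+1}$ differ only inside $I_n$.

An orbit is {\it in state $i$} at a visit $t$ if $|y_t-a_i(x_t)|\leq\eps$. The step starting at $t$ is {\it contracting} if $y_t$ is at distance at least $\eps$ from all $r_i(x_t)$. A pair of visits $t<t'$ is {\it $n$-admissible} if $[t,t')$ contains no visit to $I_n$ and, for each $k<n$, all its visits to $I_k$ lie in $[t+3M_k,t'-3M_k]$. We prove along with the construction:
\begin{itemize}
\item[$(P_n)$] {\it Let $\mu\in\Sigma_n$ and let $t<t'$ be $n$-admissible. An orbit in state $i$ at $t$ is in state ${\sf w}(i)$ at $t'$, where ${\sf w}$ is the $n$-word of the times $[t,t')$.}
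\end{itemize}
Outside $I_0$ we have $|S|\geq\eps_0/B>2\eps$. So a step which starts in some state, at a visit outside $I_0$, is contracting, and $(P_0)$ follows from (H3). Assume that stage $n$ is complete.

\medskip\noindent{\it Step 1: exclusion of parameters.} Cut each piece of $\Sigma_n$ into intervals of length between $\frac12\eps_{n-1}B^{-4}$ and $\eps_{n-1}B^{-4}$. The pieces of $\Sigma_{n+1}$ are those on which
$$\|c_n^+-c_n^-+j\beta\|>4\eps_n,\qquad\forall\ |j|\leq N_n.$$
By (\ref{cn}), each $j$ excludes at most two intervals from a piece of $\Sigma_n$. So each piece loses a proportion at most $CN_n\eps_n^{1/4}\leq\eps_n^{1/8}$.

For $\mu\in\Sigma_{n+1}$ and $k\leq n$, any two visits to $2I_k$ are more than $N_k$ apart. Since $\sum M_k/N_k\ll B^{-3}$, we get, for $x\in I_n$ and every $t>0$:
\begin{equation}\label{density}
\begin{array}{l}\hbox{at most }t/B^3\hbox{ times in }[-t,t]\hbox{ are within }5M_k\\ \hbox{of a non-zero visit to }2I_k\hbox{ for some }k\leq n.\end{array}
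\end{equation}

\noindent{\it Step 2: a window.} Fix a piece of $\Sigma_{n+1}$ and one component of $I_n$. Consider all $(x,\mu)$ with $\mu$ in this piece and $x$ in this component. On this set $x$ and the $c_k^\pm$ vary by much less than $\eps_{n-1}$. Any $B$ consecutive times contain a visit to the middle half of $I$. Applying (\ref{density}) to one $(x,\mu)$, we find integers $t_\pm$ with $M_n\leq\pm t_\pm\leq2M_n$ such that, for all these $(x,\mu)$, the times $t_\pm$ are visits and no visit to $I_k$, $k<n$, is within $4M_k$ of them.

The only visit to $I_n$ in $[-3M_n,3M_n]$ is $0$. So the $n$-letters at the other times of this window do not depend on $(x,\mu)$. By Lemma \ref{lem_sync} there is a unique integer $i_-$ which lies in the image of the word of the times $[t_--L_*,t_-)$ and is sent to $0$ by the word of the times $[t_-,0)$. Let $-i_+$ be the corresponding integer for the reversed system, at time $t_+$. Let $u_{n+1}(x,\mu)$ and $v_{n+1}(x,\mu)$ be the positions at time $0$ of the orbits with $y_{t_-}=a_{i_-}(x_{t_-})$ and $y_{t_+}=r_{i_+}(x_{t_+})$, respectively.

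\medskip\noindent{\it Step 3: the points $c_{n+1}^\pm$.} Take an orbit in state $i_-$ at $t_-$. By $(P_n)$ it is in state $0$ at time $0$. Again by $(P_n)$, all its steps in $[t_-,0]$ are contracting, except possibly those starting in $[t',t'+3M_k)$ for a visit $t'<0$ to some $I_k$, $k<n$. By (\ref{density}), these steps occupy at most $t/B^3$ of the times in $[-t,0]$, and none in $[-N_0/2,0]$. A step lasts at most $B$. Hence, for each visit $-t\in[t_-,0)$,
$$|\partial y_0/\partial y_{-t}|\leq\min\{\eps,\eps^{t/(3B)}\}.$$
In particular,
\begin{equation}\label{close}
|y_0-u_{n+1}|\leq\eps_{n+1}^2\quad\hbox{for every orbit in state }i_-\hbox{ at }t_-.
\end{equation}
The derivative of a step in $(x,\mu)$ is at most $2B$ if it is contracting, and at most $(2C_0)^B$ otherwise. The chain rule, with (H3) for the last step, gives $|u_{n+1}-a_0|_1\leq B^3\eps$. The symmetric statements hold for $v_{n+1}$. Thus $S_{n+1}:=u_{n+1}-v_{n+1}$ satisfies (\ref{slopes}) with $2B$ in place of $B$.

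We claim that $|S_{n+1}-S_n|\leq2\eps_n^2$, where $S_0=S$. For $n=0$ this holds because $|u_1-a_0|\leq\eps=\eps_0^2$, and likewise for $v_1$. For $n\geq1$, let $t_-',i_-'$ be the data of the previous stage. The pair $t_-<t'_-$ is $n$-admissible and $t'_--t_-\geq L_*$. By $(P_n)$ and the uniqueness of $i'_-$, the orbit defining $u_{n+1}$ is in state $i_-'$ at $t_-'$. So (\ref{close}) at the previous stage gives $|u_{n+1}-u_n|\leq\eps_n^2$, and likewise for $v_{n+1}$.

Therefore $S_{n+1}$ has a unique zero $c^\pm_{n+1}$ in $I_n^\pm$, and (\ref{cn}) holds. On $I_n\setminus I_{n+1}$ we have $|S_{n+1}|\geq\eps_{n+1}/(2B)>2\eps_{n+1}^2$, and $S_{n+1}>0$ exactly on $J_{n+1}$.

\medskip\noindent{\it Step 4: proof of $(P_{n+1})$.} Let $t_{++}\leq t_++2B$ be the first visit after $t_++L_*$. Given an $(n+1)$-admissible pair, remove the window $[t_-,t_{++}]$ around each visit to $I_n$. The remaining intervals are $n$-admissible, and $(P_n)$ applies to them. Each window is preceded by such an interval of length at least $L_*$. So, up to a translation by $m\Z$, the orbit enters the window in state $i_-$. It remains to follow it through one window, with $x\in I_n\setminus I_{n+1}$.

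Suppose that $x\in J_{n+1}$. By (\ref{close}) and its reversed form, the orbit lies above all orbits which are within $\eps$ of $r_{i_+}$ at time $t_+$, and below their translates by $m$. Thus
$$r_{i_+}(x_{t_+})+\eps\leq y_{t_+}\leq r_{i_++m}(x_{t_+})-\eps.$$
Let ${\sf v}$ be the word of the times $(t_+,t_{++})$. There is no visit to $I_0$ in $[t_+,t_{++}]$. By (H3) and $(P_0)$, the orbits of the two bounds are in states ${\sf v}(i_+)$ and ${\sf v}(i_++m-1)$ at $t_{++}$. By (\ref{dual1}) and the choice of $i_+$, ${\sf v}$ is constant on $[i_+,i_++m-1]$. So our orbit is in state ${\sf v}(i_+)$ at $t_{++}$.

This is the predicted state. Indeed the $(n+1)$-letter at time $0$ sends $0$ to $0$. The word ${\sf w}$ of the times $(0,t_+]$ satisfies $\tilde{\sf w}(-i_+)=0$, so ${\sf w}(-1)<i_+\leq{\sf w}(0)$ by (\ref{dual}). As ${\sf w}(0)\leq{\sf w}(-1)+m$, we get ${\sf w}(0)\in[i_+,i_++m-1]$.

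If $x\notin J_{n+1}$, the same argument gives the state ${\sf v}(i_+)-m$. The letter at time $0$ sends $0$ to $-1$, and ${\sf w}(-1)\in[i_+-m,i_+-1]$, so this is again the predicted state. The induction is complete.

\medskip\noindent{\it Step 5: conclusion.} The set $\Sigma_\infty=\bigcap\Sigma_n$ contains at least half of every piece. Let $\mu\in\Sigma_\infty$ and $c_\infty^\pm=\lim c_n^\pm$. We have $\sum_k4\eps_k\cdot 4M_k\leq B^{-3}$. Hence, by Birkhoff's theorem, the following hold for $x$ in a subset of $I$ of positive measure:
\begin{itemize}
\item $x_t\notin I_k$ for all $k$ and $0\leq t<3M_k$, and $x_t\neq c_\infty^\pm$ for all $t$;
\item the times lying at most $3M_k+B$ after a visit to some $I_k$ have density at most $B^{-3}$.
\end{itemize}
Start at $y_0=a_0(x)$. If a visit $t>0$ lies in no interval $[t',t'+3M_k]$ with $x_{t'}\in I_k$, then $0<t$ is $n$-admissible for large $n$. So the orbit is in the state predicted by the words of $[c_\infty^-,c_\infty^+]$, and its next step is contracting. Its upper exponent is thus at most $\frac{\ln\eps}{2B}+\frac{\ln C_0}{B^3}<0$, which is (ii). By Lemma \ref{lem_sync} we also get
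$$\rot(\mu)=m(c_\infty^+-c_\infty^-)+{\rm const},\qquad\mu\in\Sigma_\infty.$$
For $n\geq1$, the piece of $\Sigma_n$ containing $\mu$ contains some $\mu'\in\Sigma_\infty$ with $|\mu'-\mu|\geq\frac1{10}\eps_n^{1/4}B^{-4}$. Since $|c^\pm_\infty-c_n^\pm|\leq\eps_n$, (\ref{cn}) shows that the difference quotient of $\rot$ between $\mu$ and $\mu'$ is at least $B^{-3}$. This is (i).\qed

\section{The return map near the end of a resonance interval}\label{sec_return}

We write $\partial_\omega=\la\omega,\partial_\theta\ra$. A function on a torus has a {\it simple maximum} if its maximum is attained at a single point and is non-degenerate. Simple minima are defined likewise.

\subsection{A foliation by invariant graphs}

\begin{Lemma}\label{lem_fol}
Let $E_0$ be a KAM parameter of $f_0$, and let $\CI$ be an open interval containing $E_0$. There are $k\in\Z^2$ and a neighbourhood $\CV$ of $f_0$ in $C^\infty(\T^3)$ with the following property. For $f\in\CV$ there are smooth functions $e:\T\to\CI$ and $Y(\theta,\psi)$, depending smoothly on $f$, such that $Y-\la k,\theta\ra-\psi$ is periodic and
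$$\partial_\psi Y>0,\qquad\partial_\omega Y=e(\psi)+f(\theta,Y).$$
A small change of $f$ supported away from the graph of $Y(\cdot,\psi_0)$ does not change $(Y,e)$ for $\psi$ near $\psi_0$.
\end{Lemma}

This is a translated torus theorem in the tradition of R\"ussmann and Herman; see \cite{DO26} for a version for maps. It is proved in \ref{app}. In the variable $\psi$ defined by $\varphi=Y(\theta+\omega t,\psi)$, Eq. (\ref{circle}) becomes
\begin{equation}\label{normal}
b(\theta+\omega t,\psi)\,\psi'=E-e(\psi),\qquad b:=\partial_\psi Y>0.
\end{equation}
So $e(\T)$ is the resonance interval on which $\rho=\la k,\omega\ra$. Our first condition is
\begin{itemize}
\item[(G1)] {\it $e$ has a simple maximum $E_*$.}
\end{itemize}
We shift $\psi$ so that $E_*=e(0)$, and put $\eta=E-E_*$.

\subsection{Convergence of the return map}

\begin{Lemma}\label{lem_return}
Assume (G1) and fix a large integer $l$. There are $g\in C^l(\T^2\times[0,\eta_0])$ with $1+\partial_\omega g>0$, and a function $T(\eta)$, with the following property. For $0<\eta\leq\eta_0$, the times $t_n$ at which a solution to (\ref{normal}) crosses $\psi=n$ are given, after a smooth quasi-periodic change of variable $t_n\mapsto w_n$, by
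\begin{equation}\label{Psi}
w_{n+1}=\Psi_\theta(w_n):=w_n+T(\eta)+g(\theta+\omega w_n,\eta).
\end{equation}
The function $g_0:=g(\cdot,0)$ is $C^\infty$, and $f\mapsto g_0\in C^l(\T^2)$ is of class $C^l$. Moreover $T'<0$, $T\to\infty$ as $\eta\to0$, and all derivatives of the inverse function $\eta(T)$ tend to $0$.
\end{Lemma}

\Proof Put $v=E-e(\psi)$ and $\varpi=\|\psi\|+\sqrt\eta$, so that $v\asymp\varpi^2$ and $dt/d\psi=b/v$. Define functions $Z_j(\theta,\psi,\eta)$ of zero mean in $\theta$, and $c_j(\psi,\eta)$, by
$$b\,(1+\partial_\omega Z_0)=c_0,\qquad b\,\partial_\omega Z_{j+1}+v\,\partial_\psi Z_j=c_{j+1}.$$
After division by $b$, each equation determines $c_j$ by its mean, and then $Z_j$ because $\omega$ is Diophantine. We have $c_0>0$. Give weight $1$ to $\psi$ and weight $2$ to $\eta$. By induction, $Z_j$ and $c_j$ vanish to order $j+1$ at $\psi=\eta=0$ for $j\geq1$.

Take $N$ much larger than $l$, and a cut-off $\zeta(\psi)$ equal to $1$ near $\Z$. Put $Z=Z_0+\zeta\sum_{j=1}^NZ_j$ and $c=c_0+\zeta\sum_{j=1}^Nc_j$. If $\eta_0$ and the support of $\zeta$ are small, then $c>0$ and $1+\partial_\omega Z>0$. The new time $\tilde t=t+Z(\theta+\omega t,\psi,\eta)$ satisfies
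$$\frac{d\tilde t}{d\psi}=\frac cv+V(\theta+\omega\tilde t,\psi,\eta).$$
Here $V$ is $\partial_\psi Z-\zeta\sum_{j<N}\partial_\psi Z_j$, written in the new variable. It is smooth and equals $\partial_\psi Z_N$ near $\psi\in\Z$, so it vanishes there to weighted order $N$.

For $0\leq\psi\leq1$ put $Q(\psi,\eta)=\int_{1/2}^\psi c/v$ and $w=\tilde t-Q$. Then
\begin{equation}\label{wode}
\frac{dw}{d\psi}=V\big(\theta+\omega(w+Q),\psi,\eta\big).
\end{equation}
We have $\partial_\eta^jQ=O(\varpi^{-1-2j})$, also after differentiation with respect to $f$. So each derivative of the right side of (\ref{wode}) in $(\theta,w,\eta,f)$ costs at most a factor $\varpi^{-3}$, and derivatives in $(\theta,w)$ cost nothing. Hence the derivatives up to order $l$ are continuous up to $\eta=0$. The solution of (\ref{wode}) has the form $w(1)=w(0)+g(\theta+\omega w(0),\eta)$, and $g$ has the stated properties.

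Let $w_n$ be the value of $\tilde t-Q(0,\eta)$ at $\psi=n$. Then (\ref{Psi}) holds with $T=\int_0^1c/v$. Finally $T\asymp\eta^{-1/2}$, $-T'\asymp\eta^{-3/2}$ and $T^{(j)}=O(\eta^{-1/2-j})$, which gives $\eta^{(j)}(T)=O(T^{-2-j})$.\qed

\medskip

For fixed $\eta>0$, the speed $\psi'$ is bounded above and below. So $(\Psi_\theta^n)'$ is comparable to the derivative of the flow from $t_0$ to $t_n$, and
\begin{equation}\label{rho}
\rho(E)=\la k,\omega\ra+\frac1{\bar T},\qquad\bar T:=\lim_{n\to\infty}\frac{w_n}n.
\end{equation}

\subsection{Connections and the Mather function}\label{sec_mather}

By continued fractions, we can choose a unit vector $\omega^\perp$ orthogonal to $\omega$ and a sequence $k_j\in\Z^2$ such that
\begin{equation}\label{approx}
\la k_j,\omega\ra\to+\infty,\qquad\la k_j,\omega^\perp\ra<0,\qquad|k_j|\,|\la k_j,\omega^\perp\ra|\leq C,
\end{equation}
and such that the last product tends to $0$ unless the slope of $\omega$ is of bounded type.

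We say that $g_0$ has a {\it connection} at $\mu_0\in\R$ if $G_\infty:=\mu_0+g_0$ has the following properties.
\begin{itemize}
\item $0$ is a regular value, and $\{G_\infty\leq0\}$ is a single disc, whose boundary has positive curvature.
\item Let $p,p'\in\R^2$ be the points of a lift of this disc at which $\la\cdot,\omega^\perp\ra$ is largest and smallest. For some primitive ${\sf e}_1\in\Z^2$, the vector $p'+{\sf e}_1-p$ is a positive multiple of $\omega$, and $G_\infty>0$ on the open segment from $p$ to $p'+{\sf e}_1$.
\end{itemize}
The width of the disc in the direction $\omega^\perp$ has negative derivative in $\mu_0$. So a connection persists, and varies smoothly, when $g_0$ is perturbed.

\begin{Lemma}\label{lem_conn}
If $g_0$ has a simple minimum, then it has a connection.
\end{Lemma}

\Proof For $\mu_0$ slightly below $-\min g_0$, the set $\{G_\infty\leq0\}$ is a small disc of positive curvature, and its width takes all small values. Choose ${\sf e}_1$ which minimizes $\la k,\omega^\perp\ra$ among the $k\in\Z^2$ with $\la k,\omega^\perp\ra>0$ and $0<\la k,\omega\ra\leq L$, where $L$ is large. It is primitive. Choose $\mu_0$ so that the width is $\la{\sf e}_1,\omega^\perp\ra$. If the translate of the disc by $k$ met the open segment, we would have $0<\la k,\omega^\perp\ra<\la{\sf e}_1,\omega^\perp\ra$ and $0<\la k,\omega\ra<\la{\sf e}_1,\omega\ra$. This contradicts minimality.\qed

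\medskip

Write the segment as $\theta_0+y\omega$, $y^-\leq y\leq y^+$, with midpoint $y=0$. The map $h(y)=y+G_\infty(\theta_0+y\omega)$ is an increasing diffeomorphism of $[y^-,y^+]$. Its only fixed points are $y^\pm$, where $h'=1$ and $h''>0$. We recall some classical facts about such maps (see \cite{Yoc95}). The limits
\begin{equation}\label{szekeres}
X_\pm(y)=\lim_{n\to\pm\infty}\frac{h^{n+1}(y)-h^n(y)}{(h^n)'(y)}
\end{equation}
are smooth and positive on $(y^-,y^+)$. The {\it Fatou coordinates} $\Theta_\pm(y)=\int_0^ydy/X_\pm$ are diffeomorphisms onto $\R$ with $\Theta_\pm\circ h=\Theta_\pm+1$. Up to a constant, they are determined near $y^\pm$ by the germs of $h$.

They also depend smoothly on $g_0$, with a finite loss of derivatives. Indeed, near $y^\pm$ the equation $\Theta\circ h=\Theta+1$ is solved up to $O(|y-y^\pm|^N)$ by the sum of a pole, a logarithm and a polynomial. The error is then summed along the orbit. This series can be differentiated for large $N$, since $h^n(y)-y^\pm=O(1/|n|)$ and the derivatives of $h^n$ grow at most polynomially.

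The {\it Mather function} of the connection is the $1$-periodic function
$$\CM:=\Theta_+\circ\Theta_-^{-1}-{\rm id}.$$
Our second condition is
\begin{itemize}
\item[(G2)] {\it $g_0$ has a connection whose Mather function has a simple maximum.}
\end{itemize}

\begin{Theorem}\label{thm_edge}
If (G1) and (G2) hold, then $\CN(f)$ has positive measure in $(E_*,E_*+\eta)$ for every $\eta>0$.
\end{Theorem}

\section{Slow-fast dynamics and proof of Theorem \ref{thm_edge}}\label{sec_verify}

\subsection{Reduction to a slow-fast map}

Complete ${\sf e}_1$ to a basis $({\sf e}_1,{\sf e}_2)$ of $\Z^2$. Choose the sign of ${\sf e}_2$ and the unit of time so that $\omega={\sf e}_2+\beta{\sf e}_1$. The number $\beta$ is Diophantine. We use the coordinates $\theta=\theta_0+x{\sf e}_1+y\omega$, in which the lattice is generated by $(1,0)$ and $(-\beta,1)$. The vectors (\ref{approx}) become $(-\delta,m)$, where
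\begin{equation}\label{mdelta}
m\to\infty,\qquad\delta>0,\qquad m\beta\equiv\delta\ \ {\rm mod}\ 1,\qquad m\delta\leq C,
\end{equation}
and $m\delta\to0$ unless $\beta$ is of bounded type. All limits below are taken along this sequence.

Put $T=m+\mu$, with $\mu$ near $\mu_0$, and $G(x,y)=\mu+g(\theta,\eta(T))$. By Lemma \ref{lem_return}, $G\to\mu+g_0$ in $C^l$ as a function of $(x,y,\mu)$. The return map is $\Psi_x(y)=y+m+G(x,y)$. Since $G(x,y+m)=G(x+\delta,y)$, we have $\Psi_x^n=P_x^n+nm$, where $P^n(x,y)=(x+n\delta,P_x^n(y))$ and
$$P(x,y)=\big(x+\delta,\ y+G(x,y)\big),\qquad(x,y)\in\T\times\R.$$

The disc of the connection is $\{0\leq x\leq1,\ \alpha^-(x)\leq y\leq\alpha^+(x)\}$. Its tips are $(0,y^+)$ and $(1,y^-)$. On the cylinder $\T\times\R$ the segment $\{0\}\times[y^-,y^+]$ joins them. The disc and the segment form a closed {\it chain} $\Gamma_0$, which meets each vertical line in an interval. The chains $\Gamma_i=\Gamma_0+i(-\beta,1)$ are disjoint, hence ordered by $i$, and $G_\infty>0$ off their union. Choose a smooth closed graph $\gamma_0$ strictly between $\Gamma_{-1}$ and $\Gamma_0$, and let $\gamma_i$ be its translates. Orbits cross $\gamma_i$, and the nearby parallel curves, only upwards.

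Fix a small $d>0$. For $|x|\leq2d$ the disc does not meet the line $y=0$, so this line too is crossed only upwards. For $d/2\leq x\leq1-d/2$, let $\CA$ and $\CR$ be thin tubes around $\alpha^-$ and $\alpha^+$. Over this range of $x$, for small $\delta$ and $\mu$ close to $\mu_0$, $P$ maps $\CA$ into itself and contracts its fibres. The same is true for $P^{-1}$ and $\CR$. The sign of $G_\infty$ also shows that, for $3d/4\leq x\leq1-3d/4$, after a bounded number of iterates,
\begin{equation}\label{capture}
\begin{array}{l}\hbox{a point between }\gamma_0\hbox{ and }\CR\hbox{ is in }\CA,\\ \hbox{and a point above }\CR\hbox{ is above }\gamma_1.\end{array}
\end{equation}
Under $(x,y)\mapsto(-x,-y)$ the map $P^{-1}$ has the same form as $P$, with the roles of $\CA$ and $\CR$ exchanged. So we only prove statements on forward orbits.

We use two elementary estimates. First, the derivatives of order at most $3$ of $P^n$ in $(x,y,\mu)$ are bounded by $e^{Cn}$, with $C$ independent of $d$. The second is the following.

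\begin{Lemma}\label{lem_contr}
Let $y_j=h_j(z,y_{j-1})$ and $\tilde y_j=h_j(z,\tilde y_{j-1})$ depend on a parameter $z$, where the derivatives of $h_j$ of orders $1,\dots,k+1$ are uniformly bounded. Assume that $y_{j-1},\tilde y_{j-1}$ lie in an interval of length at most $1$ on which $|\partial_yh_j|\leq\vartheta<1$. If the derivatives of $y_0,\tilde y_0$ of orders $1,\dots,k$ are at most $K\geq1$, then those of $y_n$ are at most $C(1+K^p\vartheta^{n/2})$, and $\|y_n-\tilde y_n\|_{C^k}\leq CK^p\vartheta^{n/2}$. Here $p$ depends only on $k$.
\end{Lemma}

\Proof A derivative of $y_j$ equals $\partial_yh_j$ times the same derivative of $y_{j-1}$, plus a polynomial in derivatives of lower order. Sum the geometric series and use induction on the order, first for $y_j$ and then for $y_j-\tilde y_j$.\qed

\subsection{Passage through the tips}

Let $n_1=\lfloor d/\delta\rfloor$. For $|x|\leq d/4$ define
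$$A(x)=P^{n_1}_{x-n_1\delta}\big(\alpha^-(x-n_1\delta)\big),\qquad R(x)=P^{-n_1}_{x+n_1\delta}\big(\alpha^+(x+n_1\delta)\big),$$
where the argument of $\alpha^\pm$ is taken mod $1$.

\begin{Lemma}\label{lem_tip}
For $\mu$ near $\mu_0$ and small $\delta$, the functions $A$ and $R$ have unique zeros $x_A$ and $x_R$, which are simple. If $\mu\to\mu_0$ and $\delta\to0$, then $x_A,x_R\to0$ and
$$A(x_A+\delta z)\to\Theta_-^{-1}(z),\qquad R(x_R+\delta z)\to\Theta_+^{-1}(z)\qquad\hbox{in }C^2_{\rm loc}(\R).$$
\end{Lemma}

\Proof Let $\mu\to\mu_0$ and $\delta\to0$. Locally uniformly in $x<0$ we have $A(x)\to\alpha^-(x)<0$. Locally uniformly in $x>0$ we eventually have $A(x)>0$, because $G_\infty>0$ there between $\gamma_0$ and $y=0$. So $A$ has zeros, and they tend to $0$. It now suffices to prove the following claim: {\it if $x\to0$ and $A(x)\to y\in(y^-,y^+)$, then $\delta A'(x)\to X_-(y)$, and $\delta^2A''(x)$, $\delta^3A'''(x)$ are bounded.} Indeed, $A'$ is then positive at every zero, and the rescaled functions converge in $C^2$ to the solution of $y'=X_-(y)$, $y(0)=0$.

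Let $(x+j\delta,y_j)$, $-n_1\leq j\leq0$, be the orbit ending at $(x,A(x))$. Put $p_j=\delta\,\partial_xy_j$ and $\Delta_j=y_{j+1}-y_j$. Then
\begin{equation}\label{rec}
p_{j+1}=(1+G_y)p_j+\delta G_x,\qquad\Delta_{j+1}=(1+\bar G_y)\Delta_j+\delta\bar G_x,
\end{equation}
where the bars denote averages over the segment joining two successive points.

Fix a large $N$, put $y'=h^{-N+1}(y)$, and then fix $d'>0$ so small that $\alpha^+<y'$ on $[-d',0)$. Let $j'$ be the last index with $x+j\delta\leq-d'$. Up to $j'$ the orbit follows $\alpha^-$, and both recursions are uniformly contracting. So $p_{j'}/\delta$ and $\Delta_{j'}/\delta$ have the same limit, namely the value of $-\partial_xG_\infty/\partial_yG_\infty$ at $(-d',\alpha^-(-d'))$. This value is positive.

We have $y_{-N}\to h^{-N}(y)<y'$, and after $j'$ the level $y'$ is crossed only upwards. Thus $y_j<y'$ for $j'\leq j\leq-N$. Near the tip $(0,y^-)$ we have $G_x\geq c>0$. By induction, for these $j$ the orbit increases, stays near the tip, and $p_j,\Delta_j>0$. The coefficients in (\ref{rec}) are positive, and their ratios are $1+O(\Delta_j+\delta)$. Hence
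$$\Big|\ln\frac{p_{j+1}}{\Delta_{j+1}}\Big|\leq\Big|\ln\frac{p_j}{\Delta_j}\Big|+C(\Delta_j+\delta).$$
The errors add up to at most $C(y'-\alpha^-(-d')+d')+o(1)$. In the last $N$ iterates,
$$p_0=(h^N)'(h^{-N}y)\,p_{-N}+o(1),\qquad\Delta_{-N}\to h^{-N+1}(y)-h^{-N}(y).$$
Let $d'\to0$ and then $N\to\infty$. By (\ref{szekeres}), $p_0\to X_-(y)$.

Now keep $N$ and $d'$ fixed. For $j'\leq j\leq-N$ we have $p_j\asymp\Delta_j$, so $\sum(p_j+\delta)$ is bounded. Put $q_j=\delta^k\partial_x^ky_j$, first with $k=2$ and then with $k=3$. Then
$$q_{j+1}=(1+G_y)q_j+O\big((p_j+\delta)^2\big),$$
where for $k=3$ we use the result for $k=2$. Since $p_{j+1}\geq(1+G_y)p_j$ and $p_{j+1}\geq c(p_j+\delta)$, the ratio $|q_j|/p_j$ increases by at most $C(p_j+\delta)$ at each iterate. It is $O(\delta)$ at $j'$ by Lemma \ref{lem_contr}. So $q_j=O(p_j)$ up to $j=-N$, and $q_0$ is bounded.\qed

\medskip

There is $\kappa>0$, depending only on $g_0$ and $d$, such that $\lambda:=e^{-\kappa/\delta}$ has the following property near $x=0$:
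\begin{equation}\label{track}
\begin{array}{l}\hbox{an orbit which was in }\CA\hbox{ exactly }n_1\hbox{ iterates before reaching}\\ \hbox{the abscissa }x\hbox{ arrives within }\lambda^3\hbox{ of }A(x).\end{array}
\end{equation}
This holds in $C^2$ with respect to $(x,\mu)$ if the initial position is bounded in $C^2$. To see it, apply Lemma \ref{lem_contr} up to the abscissa $-d/2$, which gains a factor $e^{-c/\delta}$. Apply it again, in a thinner tube, up to a fixed abscissa $-d'$. The remaining iterates lose at most $e^{Cd'/\delta}$, and we take $d'\ll c/C$.

\medskip

We now choose the parameters. Since $\partial_\mu G\to1$ and $1+G_y>0$, we have $\partial_\mu A\geq\frac12$ and $\partial_\mu R\leq0$. So $x_A$ decreases with $\mu$, $x_R$ does not decrease, and $Z:=(x_R-x_A)/\delta$ is continuous and increasing. For fixed $\mu$, the first argument in the proof of Lemma \ref{lem_tip} shows that $x_A,x_R$ tend to the abscissas of the tips of $\{\mu+g_0\leq0\}$. Hence $Z\to\pm\infty$ for fixed $\mu\gtrless\mu_0$. Thus $Z$ takes any given value at some $\mu$ tending to $\mu_0$. While $Z$ is bounded, Lemma \ref{lem_tip} gives, in $C^2_{\rm loc}$,
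\begin{equation}\label{split}
(A-R)(x_A+\delta z)=\Theta_+^{-1}\big(z+\CM(z)\big)-\Theta_+^{-1}(z-Z)+o(1).
\end{equation}
Let $z_*$ be the maximum point of $\CM$. For $Z=-\CM(z_*)$, (G2) shows that the main term of (\ref{split}) is non-positive and vanishes only on $z_*+\Z$, with negative second derivative. For this parameter, let $\DD$ be the half-open interval of length $\delta$ centred at $x_A+\delta z_*$.

The number $\sup_\DD(A-R)$ increases with $\mu$. By (\ref{split}) it runs through $[-\lambda^2,\lambda^2]$ on an interval $\Sigma$, on which $Z\to-\CM(z_*)$ and $x_A$ moves by $o(\delta)$. For $\mu\in\Sigma$ we have $-\partial_x^2(A-R)\asymp\delta^{-2}$ within $c\delta$ of the centre of $\DD$, and $A-R\leq-c'<0$ on the rest of $\DD$. Let $I$ be the interval of length $2\lambda$ centred at the maximum point of $A-R$ for $\mu=\max\Sigma$. By monotonicity in $\mu$,
\begin{equation}\label{outside}
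A-R\leq-\lambda^2\quad\hbox{on }\DD\hbox{ outside the middle half of }I,\qquad\forall\ \mu\in\Sigma.
\end{equation}

A {\it loop} is a sequence of iterates along which $x$ goes once around $\T$, starting and ending within $2\delta$ of $\frac12$. It meets $\DD$ exactly once. It is {\it regular} if it does not meet $I$.

\begin{Lemma}\label{lem_loop}
Let $d$ be small and $\mu\in\Sigma$. A regular loop maps $\CA$ into $\CA$, with derivative in $y$ at most $\frac12$ and with bounded derivatives of orders $1,2,3$ in $(x,\mu,y)$. Its inverse has the same properties on $\CR$.
\end{Lemma}

\Proof The orbit stays in $\CA$ up to the abscissa $-d/2$. By (\ref{track}), its reversed form and (\ref{outside}), when it reaches $\DD$ it lies below the preimage of $\CR$ under $P^{n_1}$. So $n_1$ iterates later it lies between $\gamma_0$ and $\CR$. By (\ref{capture}) it is back in $\CA$ before the abscissa $2d$. The iterates with $|x|\leq2d$ produce derivatives at most $e^{Cd/\delta}$. The iterates with $\frac14\leq x\leq\frac12$ contract at a rate independent of $d$. For small $d$, Lemma \ref{lem_contr} gives the result.\qed

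\subsection{Verification of (H1)--(H3)}

\noindent{\it The maps $F_x$.} We first straighten $\Psi_x$. On $[-m/2,\Psi_x(-m/2)]$ put $\Xi_x(y)=y$ for $y\leq m/4$ and $\Xi_x(y)=\Psi_x^{-1}(y)+m$ for $y\geq3m/8$. In between, interpolate with a cut-off of slope $O(1/m)$. Extend $\Xi_x$ to $\R$ by $\Xi_x\circ\Psi_x=\Xi_x+m$. It is an increasing diffeomorphism, and $\Xi^{\pm1}$ have bounded first derivatives for $|y|\leq3m$. Define
$$F_x(y):=\Xi_{x+\beta}\big(\Xi_x^{-1}(y)-1\big).$$
Since $\Psi_{x+\beta}(y-1)=\Psi_x(y)-1$, the map $F_x$ commutes with $y\mapsto y+m$. The first derivatives of $F^{\pm1}$ are bounded. From $F^t_x=\Xi_{x+t\beta}\circ(\Xi_x^{-1}-t)$ we get
\begin{equation}\label{rot}
\rot(\mu)=-m/\bar T
\end{equation}
and, for $t=nm+j$,
\begin{equation}\label{FP}
F_x^t\big(\Xi_x(y)\big)=\Xi_{x+t\beta}\big(P_x^n(y)-j\big)-nm.
\end{equation}

\noindent{\it The constants.} Choose $\tau>1$ and $\gamma$ with $\|j\beta\|\geq\gamma|j|^{-\tau}$. The second condition in (\ref{sizes}) reads $20\,m\delta\,\tau\ln\tau\leq\kappa$. If $\beta$ is of bounded type, any $\tau>1$ is allowed, and we take $\tau$ close to $1$. Otherwise $m\delta\to0$. So this condition holds in both cases. The first condition holds for
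$$K:=\lfloor\lambda^{-\frac1{2\tau}}\rfloor,\qquad\eps:=2^{-K/4}.$$

\noindent{\it The curves.} Tubes and loops for $\Gamma_i$ are defined by translation. If an orbit of $P$ starts at the abscissa $x$, its abscissa relative to $\Gamma_i$ after $n$ iterates is
$$x+i\beta+n\delta=x+(i+nm)\beta.$$
Let $x\in I$ and $-m/2<i\leq m/2$. Visits are at least $c\lambda^{-1/\tau}$ apart, and a loop has about $1/\delta$ iterates. So at least $K\lambda^{-\frac1{3\tau}}$ loops of $\Gamma_i$ in the past and in the future are regular. The only exception is the current loop when $i=0$.

Let $\hat a_i(x,\mu)$ be the position at $n=0$ of the orbit which starts on the centre of the tube $\CA$ of $\Gamma_i$, $K$ loops before the current one. Define $\hat r_i$ in the same way from $\CR$, $K$ loops after the current one. The numbers of iterates are chosen independently of $(x,\mu)\in I\times\Sigma$. Put $a_i=\Xi_x(\hat a_i)$ and $r_i=\Xi_x(\hat r_i)$, and extend to all $i$ by periodicity.

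\medskip\noindent{\it Proof of (H1).} By Lemmas \ref{lem_contr} and \ref{lem_loop}, the orbit defining $\hat a_i$ is bounded in $C^2$ at the start of the current loop. A bounded number of loops changes distances and derivatives by at most $e^{C/\delta}=\lambda^{-C/\kappa}$. This gives the bounds on derivatives. The point $\hat a_i$ lies above $\gamma_i$, and $\hat r_{i-1}$ lies below it, both at a distance bounded from below. If $i\neq0$, then at the end of the current loop the orbits of $\hat a_i$ and $\hat r_i$ lie in $\CA$ and $\CR$, so $\hat r_i-\hat a_i\geq\lambda^{C/\kappa}$. The last two inequalities of (H1) follow since $a_0-r_0=o(1)$.

\medskip\noindent{\it Proof of (H2).} Near $\Gamma_0$ the map $\Xi_x$ is the identity. By (\ref{track}), $S=A-R+O(\lambda^3)$ in $C^2$. Thus $\partial_x^2S\leq-1$ and $\partial_\mu S\geq\frac14$. By (\ref{outside}), $J(\mu)$ lies in the middle half of $I$. It is empty at $\min\Sigma$, and its length at $\max\Sigma$ is at least $c\lambda\delta>\lambda^2$.

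\medskip\noindent{\it Proof of (H3).} By periodicity we may assume $|i|\leq m/2$. Let $r_{i-1}+\eps\leq\Xi_x(y)\leq r_i-\eps$, and follow the orbit of $y$ under $P$. By Lemma \ref{lem_loop}, the preimage of the tube $\CR$ of $\Gamma_i$ from $K$ loops later lies within $\lambda^{-C}2^{-K}\ll\eps$ of $\hat r_i$. So after these loops the upper endpoint of our interval is below this tube. It is also above $\gamma_i$, so it enters the tube $\CA$ of $\Gamma_i$ by (\ref{capture}). Similarly, the lower endpoint passes above the tube $\CR$ of $\Gamma_{i-1}$, then above $\gamma_i$, and then enters the same tube $\CA$. By monotonicity, the whole interval lies in this tube after $K+O(1)$ loops. At that moment the first derivatives of the orbit in $(x,\mu,y)$ are at most $e^{CK/\delta}$.

Let $t$ be the next visit, and write $t=nm+j$ with $-m/2<i-j\leq m/2$. The later loops of $\Gamma_i$ completed before the $n$-th iterate are regular, and their number is much larger than $K/\delta$. By Lemmas \ref{lem_contr} and \ref{lem_loop}, the derivatives of the orbit are bounded again before the last $K$ of them begin. During the last $K$ we compare it with the orbit defining $\hat a_{i-j}(x+t\beta)$, translated to $\Gamma_i$. Including the final incomplete loop, we obtain
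$$|P_x^n(y)-j-\hat a_{i-j}(x+t\beta)|_1\leq\lambda^{-C}2^{-K/2}\ll\eps.$$
With (\ref{FP}) this is the first inequality of (H3). The second is symmetric.

\medskip\noindent{\bf End of the proof of Theorem \ref{thm_edge}.} Theorem \ref{thm_abs} applies for all large $m$ in (\ref{mdelta}). It gives a set of $E$ of positive measure, arbitrarily close to $E_*$ from above. On this set, (ii) shows that for a set of $\theta$ of positive measure, some orbit of (\ref{circle}) has a negative exponent. Hence $\chi(E)>0$.

The monotone function $\rho$ is differentiable a.e. By (i), (\ref{rho}), (\ref{rot}) and $T'<0$, we have $\rho'>0$ a.e. on our set. The values $\varrho$ for which $(\omega,\varrho)$ is not Diophantine form a null set $\mathcal L$. Since $\rho$ is continuous and monotone, $\int_{\rho^{-1}(\mathcal L)}\rho'\leq{\rm Leb}(\mathcal L)=0$. So almost every point of our set belongs to $\CN(f)$.\qed

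\section{Proof of Theorems \ref{thm_main} and \ref{thm_dense}}\label{sec_proof}

\subsection{Genericity of (G1) and (G2)}

\begin{Proposition}\label{prop_gen}
Let $\CV$ be as in Lemma \ref{lem_fol}. The set $\CG$ of $f\in\CV$ satisfying (G1) and (G2) is open, and $\CG\cap X$ is dense in $\CV\cap X$ for the topology of $X$.
\end{Proposition}

\Proof Openness follows from the continuity of $e$, $g_0$, the connection and $\CM$. For density we use the following principle three times.

Let $f\mapsto\Lambda_f\in C^3(\T^n)$ be a $C^3$ map on an open subset of $\CV$. Assume that for each $f$ and each $b\in C^\infty(\T^n)$ there is $\dot f\in C^\infty(\T^3)$ with
\begin{equation}\label{flex}
D\Lambda(f)\dot f=b+{\rm const}+\la{\sf V},\nabla\Lambda_f\ra
\end{equation}
for some $C^1$ vector field ${\sf V}$. Then $\Lambda_f$ has a simple maximum and a simple minimum for a set of $f$ which is dense for the topology of $X$.

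To see this, take for $b$ the sines and cosines of the coordinates, and let $\dot f_i$ be the corresponding directions. At a critical point of $\Lambda_f$, the gradient of the last term of (\ref{flex}) is in the range of the Hessian. So $(\theta,\nu)\mapsto\nabla\Lambda_{f+\sum\nu_i\dot f_i}(\theta)$ is transverse to $0$ for small $\nu$. This remains true when the $\dot f_i$ are replaced by $C^\infty$-close trigonometric polynomials, which belong to $X$. By Sard's theorem we obtain Morse functions for arbitrarily small $\nu$. The last term of (\ref{flex}) vanishes at critical points, so a second perturbation of the same kind separates the critical values. This proves the principle.

\smallskip\noindent{\it The function $e$.} Add $-\nu b(\psi)$ to $f$, where $\psi$ is regarded as a function of $(\theta,\varphi)$. The graphs of Lemma \ref{lem_fol} remain invariant, for the parameters $e+\nu b$. By local uniqueness, the new function is $e+\nu b$ up to a relabelling of the graphs. So (\ref{flex}) holds, and (G1) is dense.

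\smallskip\noindent{\it The function $g_0$.} Assume (G1) and let $E=E_*$. Write the solutions in $0<\psi<1$ as $t=t(\psi;w_0)$, where $w_0=w(0)$ in (\ref{wode}). Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,\frac13]$ and $\zeta=1$ on $[\frac23,\infty)$. For small $\nu$ the curves
$$t=t\big(\psi;\ w_0+\nu\zeta(\psi)b(\theta+\omega w_0)\big)$$
form a foliation with $dt/d\psi>0$, compatible with translations of time. They are therefore the solutions of (\ref{circle}) for a smooth function $f_\nu$, which equals $f$ near the graph $\psi=0$. By Lemma \ref{lem_fol}, $Y$, $e$ and hence the functions $Z_j,c_j$ are unchanged near $\psi=0$. The function $Q$ changes only by constants near $\psi=0$ and $\psi=1$. So the variation of $g_0$ is $(1+\partial_\omega g_0)b$, up to a constant and a constant multiple of $\partial_\omega g_0$. Thus (\ref{flex}) holds. By Lemma \ref{lem_conn}, $g_0$ has a connection for a dense set of $f$.

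\smallskip\noindent{\it The function $\CM$.} Adding a constant to $g_0$, or translating it, does not change $\CM$. By the previous paragraph, it suffices to obtain (\ref{flex}) from a smooth variation of $g_0$. For $b\in C^\infty(\T)$ put
$$\tilde\Theta=\Theta_++\nu\,\zeta(\Theta_+)\,b(\Theta_+),\qquad\tilde h=\tilde\Theta^{-1}\circ(\tilde\Theta+1).$$
Then $\tilde h-h$ has compact support in the open segment. Extend it to a smooth variation of $g_0$ supported away from the disc. Up to the normalization of the Fatou coordinates, ${\rm id}+\CM$ is replaced by $({\rm id}+\nu b)^{-1}\circ({\rm id}+\CM)$. Its variation $-b\circ({\rm id}+\CM)$ is an arbitrary smooth periodic function. So (\ref{flex}) holds, and (G2) is dense.\qed

\subsection{Conclusion}

\noindent{\bf Proof of Theorem \ref{thm_main}.} Almost every $E_0\in\CI$ is a KAM parameter of $f_0=0$. Apply Lemma \ref{lem_fol} and Proposition \ref{prop_gen}, and intersect $\CV$ and $\CG$ with $X$. Since $E_*\in\CI$, Theorem \ref{thm_edge} gives ${\rm Leb}(\CN(f)\cap\CI)>0$ for $f\in\CG$. The growth of solutions follows from Theorem \ref{thm_rate}.\qed

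\medskip\noindent{\bf Proof of Theorem \ref{thm_dense}.} Let $\CI$ be an open interval with rational endpoints. For each $f_0\in X$ with a KAM parameter in $\CI$, take $\CV$ and $\CG$ as above. Let $\CV_\CI$ and $\CG_\CI$ be the unions of the sets $\CV\cap X$ and $\CG\cap X$. Then $\CG_\CI\cup(X\setminus\overline{\CV_\CI})$ is open and dense in $X$. Let $f$ belong to this set for every $\CI$. If $f$ has a KAM parameter in $\CI$, then $f\in\CV_\CI$. Hence $f\in\CG_\CI$, and Theorem \ref{thm_edge} applies.\qed

\medskip\noindent{\bf Proof of Corollary \ref{cor}.} Let $E\in\CN(f)$. The exponent of an invariant measure is the integral of $\partial_\varphi f$. Averaging along orbits which realize $A_t$ gives an invariant measure with negative exponent, and hence an ergodic one. Averaging along orbits with $\partial_\varphi\Phi^t_\theta\geq1$ gives one with non-negative exponent. So the flow is not uniquely ergodic, and it is not conjugate to a minimal linear flow. An ergodic measure with negative exponent has finitely many atoms in a.e. fibre and is carried by them \cite{RW01}. The resulting graph is not continuous, since a continuous invariant graph would make $(\omega,\rho)$ rationally dependent.\qed

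\appendix

\section{Proof of Lemma \ref{lem_fol}}\label{app}

We use the Nash-Moser theorem in the form of \cite[III.1.1.1]{Ham82}: a smooth tame map between tame spaces, whose derivative has a smooth tame family of inverses on an open set, is locally invertible with a smooth tame inverse.

Let $V\in C^\infty(\T^3\times[-1,1])$. Consider the equation
\begin{equation}\label{translated}
\partial_\omega u=\nu+V(\theta,\psi+u,\nu)
\end{equation}
for $\nu\in\R$ and $u\in C^\infty(\T^2)$ of zero mean. Near $(u,\nu,V)=0$ the linearized equation is $\partial_\omega\dot u-b\dot u-b_1\dot\nu=q$, with $b$ and $b_1-1$ small. Write $b=b_0+\partial_\omega\phi$ with $b_0\in\R$ and $\phi$ of zero mean, and put $\dot u=e^\phi w$. We get
$$(\partial_\omega-b_0)w=e^{-\phi}(q+b_1\dot\nu).$$
Since $|2\pi{\rm i}\la k,\omega\ra-b_0|\geq2\pi|\la k,\omega\ra|$, the non-zero Fourier modes of $w$ are determined with a fixed loss of derivatives. The zero mode of this equation and the condition $\int e^\phi w=0$ form an invertible $2\times2$ system for $(\int w,\dot\nu)$. This gives a smooth tame family of inverses.

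Hence there is $r$, depending only on $\omega$, with the following property. If $\|V\|_{C^r}$ is small, then for each $\psi\in\T$ Eq. (\ref{translated}) has a locally unique small solution $(u_\psi,\nu(\psi))$. It is smooth in $(\psi,V)$, and $|\partial_\psi u|+|\partial_\psi\nu|\leq C\|V\|_{C^r}$. Taking means gives $|\nu|\leq\sup|V|$.

Now let $f=f_0$ and $E=E_0+\eta$. In the linearizing variable at $E_0$, the flow is $\tilde\varphi'=\rho_0+\eta\,b(\theta+\omega t,\tilde\varphi)$, with $\rho_0=\rho(E_0)$ and $b>0$. As $(\omega,\rho_0)$ is Diophantine, $r+1$ steps of averaging give a change of variable $\varphi=H_\eta(\theta+\omega t,\hat\varphi)$, smooth in $\eta$, after which
$$\hat\varphi'=p(\eta)+\eta^{r+2}b_2(\theta+\omega t,\hat\varphi,\eta),\qquad p(0)=\rho_0,\quad p'(0)=\int b>0,$$
with $b_2$ smooth. By Chebyshev's theorem on inhomogeneous approximation, there are arbitrarily large $k\in\Z^2$ with $|\rho_0-\la k,\omega\ra|\leq C/|k|$. Use the parameter $\nu=p(\eta)-\la k,\omega\ra$ and the variable $z=\hat\varphi-\la k,\theta+\omega t\ra$. For $|\nu|\leq1/|k|$ the flow becomes
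$$z'=\nu+V(\theta+\omega t,z,\nu).$$
After a cut-off to $|\nu|\leq2/|k|$, we have $\|V\|_{C^r}=O(|k|^{-2})$. Fix $k$ large. For $f$ in a neighbourhood $\CV$ of $f_0$, the same changes of variables give an equation of the same form. The function $V$ is affine in $f$ and satisfies the same bound.

Solve (\ref{translated}) for this $V$. Since $|\nu(\psi)|<1/|k|$, the cut-off plays no role. Let $\eta(\psi)$ be the value of $\eta$ corresponding to $\nu(\psi)$, and put
$$e(\psi)=E_0+\eta(\psi),\qquad Y(\theta,\psi)=H_{\eta(\psi)}\big(\theta,\la k,\theta\ra+\psi+u_\psi(\theta)\big).$$
Then $\partial_\omega Y=e+f(\theta,Y)$. For large $k$ we have $e(\T)\subset\CI$, and $\partial_\psi Y>0$ because $\partial_\psi u$ and $\partial_\psi\eta$ are small. The last assertion of the lemma follows from local uniqueness in (\ref{translated}).\qed

\end{document}
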